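# Curvature and Optimal Approximation for Submodular Facility Location and Joint Replenishment

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the approximability of two constrained submodular minimization problems for which a constant factor has long been sought. For submodular facility location with $n$ clients, we prove a lower bound of $\Omega(\log\log n)$. This matches the best known algorithm and answers a question of Svitkina and Tardos in the negative. For costs of curvature at most $\kappa$, the optimal factor is $\Theta(\min\{\log\log n,\ \log\frac{2}{1-\kappa}\})$. For submodular joint replenishment over $T$ periods, we improve the approximation factor from $O(\log\log T)$ to $O(\log\log\log T)$ and show that this is optimal too. The lower bounds are unconditional in the value oracle model, and they hold for functions given by circuits unless NP = RP.

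## 1 Introduction

Submodular costs model economies of scale. A function $f:2^V\to\mathbb R$ is *submodular* if the gain $f(v\mid S)=f(S\cup v)-f(S)$ can only shrink as $S$ grows. It is a *polymatroid function* if it is also monotone and $f(\emptyset)=0$.

Minimizing such a function under constraints is usually very hard. Paths, trees, matchings and cardinality bounds all force polynomial approximation factors [9, 16]. Iyer, Jegelka and Bilmes [12] asked which structure makes these problems tractable, and they gave an answer in terms of the function. If $f$ has curvature $\kappa<1$, the factor is at most $1/(1-\kappa)$. For the constraints they study, this is essentially best possible.

One can also look for structure in the constraint. Two problems stand out, in which clients are divided among sites that all charge the same submodular cost. In *facility location* the sites are points of a metric space, and in *joint replenishment* they are points in time. Both have constant-factor algorithms for special cost functions [5, 17] and doubly logarithmic factors in general [1, 2]. Whether a constant is possible for all submodular costs has remained open, for facility location since 2006.

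We show that it is not, and we find the optimal factor for each problem up to a constant. The answers differ: $\log\log n$ for facility location and $\log\log\log T$ for joint replenishment. The second requires a new algorithm as well as a lower bound. For facility location we also determine the dependence on curvature, which is logarithmic in $1/(1-\kappa)$.

## 2 Problem statements, definitions and background

Throughout, $V$ is a set of $n$ *clients* and $f$ is a polymatroid function on $V$, given by a value oracle unless stated otherwise. We are also given a finite set $\mathcal F$ of *sites* and *prices* $p(v,\ell)\in[0,\infty]$. An assignment $\varphi:V\to\mathcal F$ has cost

$$\sum_{v\in V}p(v,\varphi(v))+\sum_{\ell\in\mathcal F}f(\varphi^{-1}(\ell)).\tag{1}$$

The second sum is the *opening cost*. Minimizing (1) is a constrained submodular minimization problem on the ground set $V\times\mathcal F$.

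**Problem 1 (Submodular facility location, SFL [17]).** Minimize (1) when clients and sites lie in a metric space and $p$ is the distance.

**Problem 2 (Submodular joint replenishment, SJRP [5]).** Minimize (1) when $\mathcal F=\{1,\dots,T\}$, each client $v$ has a deadline $t_v$, and $p(v,\cdot)$ is nonincreasing up to $t_v$ and infinite afterwards.

In Problem 2, clients are demands and prices are holding costs. The usual formulation allows several demands per item. It is recovered by letting $f(S)$ be the cost of ordering the items that occur in $S$, which is again a polymatroid function.

Svitkina and Tardos [17] gave an $O(\log n)$-approximation for SFL and asked for a constant. Abbasi et al. [1] gave a polynomial-time $O(\log\log n)$-approximation. Cheung et al. [5] obtained constant factors for special cases of SJRP. The general problem was studied by Nagarajan and Shi [15], and then by Bosman and Olver [2], who achieved $O(\log\log\min\{N,T\})$ for $N$ items. To our knowledge, no superconstant lower bound was known for either problem.

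### 2.1 Curvature and the Lovász extension

The *curvature* [6] of $f$ is $\kappa_f=1-\min_v f(v\mid V\setminus v)/f(v)$. If $\kappa_f\le\kappa$, then

$$(1-\kappa)\sum_{v\in S}f(v)\le f(S)\le\sum_{v\in S}f(v).\tag{2}$$

As in [12], we modulate curvature by passing from $f$ to

$$\kappa f(S)+(1-\kappa)\sum_{v\in S}f(v).\tag{3}$$

This function is at least $f$ and has curvature at most $\kappa$.

For a set function $g$ with $g(\emptyset)=0$ and $z\in\mathbb R_+^V$, the *Lovász extension* is $\hat g(z)=\int_0^\infty g(\{v:z_v>\theta\})\,d\theta$. For a polymatroid function it is monotone, positively homogeneous and subadditive [14]. Write $\wedge$ for the coordinatewise minimum. Splitting the integral at $\frac12$ gives the *merging inequality*

$$\hat f\big((a+b)\wedge\tfrac12\big)+\hat f\big((a+b-\tfrac12)^+\big)=\hat f(a+b)\le\hat f(a)+\hat f(b).\tag{4}$$

Our algorithms round the standard relaxation [4], which is solvable in polynomial time:

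$$\mathrm{LP}=\min\Big\{\sum_{v,\ell}p(v,\ell)z^\ell_v+\sum_\ell\hat f(z^\ell)\ :\ z^\ell\ge0,\ \sum_\ell z^\ell=\mathbf 1\Big\}.$$

For a partition $\mathcal P$ of $V$, let $f_{\mathcal P}(S)=\sum_{P\in\mathcal P}f(S\cap P)$. This is a polymatroid function.

**Lemma 2.1.** *If $\mathcal P'$ refines $\mathcal P$, then $f_{\mathcal P'}-f_{\mathcal P}$ is nonnegative and monotone.*

*Proof.* The difference vanishes at $\emptyset$. Adding $v\in P'\subseteq P$ changes it by $f(v\mid S\cap P')-f(v\mid S\cap P)\ge0$. ∎

### 2.2 A framework for lower bounds

A *template* consists of:

- a set $I$ of *types*, a set $\mathcal F$ of sites, and prices $p(i,\ell)$;
- for each type $i$, a set $L_i\subseteq\mathcal F$ of exactly $h$ *homes*;
- a family $\mathcal E$ of hyperedges $e\subseteq I$ with weights $\omega_e$.

Its *size* is $s=\max\{|I|,|\mathcal F|,|\mathcal E|\}$. With $L(e)=\bigcup_{i\in e}L_i$, define

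$$\mathrm{FRAC}=\sum_i\max_{\ell\in L_i}p(i,\ell)+\sum_e\omega_e\frac{|L(e)|}{h},$$

$$\mathrm{INT}=\min_{\varphi:I\to\mathcal F}\ \sum_ip(i,\varphi(i))+\sum_e\omega_e|\varphi(e)|.$$

The next lemma turns a gap between these values into hardness. It uses the hidden random sets of [9, 10, 16]. A related passage from integrality gaps to oracle bounds appears in [8].

**Lemma 2.2.** *Suppose a template of size $s\le n^{1/4}$ satisfies*

$$\mathrm{FRAC}\le F,\qquad \mathrm{INT}\ge\gamma F,\qquad (1-\kappa)\sum_e\omega_e|e|\le F.$$

*Then there is a distribution on instances of (1) with at most $n$ clients and curvature at most $\kappa$ on which every algorithm making at most $2^{n^{1/3}}$ queries pays at least $\gamma/3$ times the optimum with probability $1-o(1)$. Each client has the prices of a type, scaled by a common factor.*

*Proof.* Replace each type $i$ by $r=\lfloor n/|I|\rfloor$ clients with prices $p(i,\cdot)/r$. Let $\tilde e$ be the set of clients whose type is in $e$. For a map $\sigma$ sending every client to one of its homes, define the polymatroid functions

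$$\bar f(S)=\sum_e\omega_e\min\Big\{1,\frac{|S\cap\tilde e|}{r}\Big\},$$

$$f^\sigma(S)=\sum_e\omega_e\min\Big\{1,\ \sum_\ell\min\Big\{\frac2h,\frac{|S\cap\tilde e\cap\sigma^{-1}(\ell)|}{r}\Big\}\Big\}.$$

Since $r\ge h$, they agree on singletons, and the singleton values sum to $\sum_e\omega_e|e|$. We apply the modulation (3) to both.

*Under $\bar f$, every assignment costs at least INT.* Given an assignment of the clients, let each type follow a uniformly random one of its clients. The expected total price is unchanged. If $S_\ell$ is the set of clients at $\ell$, then $e$ uses $\ell$ with probability at most $\min\{1,|S_\ell\cap\tilde e|/r\}$. This proves the claim, since modulation only increases costs.

*Under $f^\sigma$, the assignment $\sigma$ costs at most $3F$.* Before modulation it costs at most $2\,\mathrm{FRAC}$, and modulation adds at most $F$.

*The two functions are hard to distinguish.* For a set $S$, let $S_e$ consist of the first $\min\{r,|S\cap\tilde e|\}$ clients of $S\cap\tilde e$ in a fixed order. Call $S$ *balanced* if $|S_e\cap\sigma^{-1}(\ell)|\le2r/h$ for all $e$ and $\ell$. For balanced $S$, the term of $e$ in $f^\sigma(S)$ is at least $|S_e|/r$. This is the term of $e$ in $\bar f(S)$. As $f^\sigma\le\bar f$ always, we get $f^\sigma(S)=\bar f(S)$.

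Now choose the values $\sigma(v)$ independently and uniformly among the homes. By the Chernoff bound, a fixed $S$ is unbalanced with probability at most $s^2e^{-r/(3h)}\le\sqrt n\,e^{-\sqrt n/6}$.

Fix the algorithm's random bits and run it on $\bar f$. With probability $1-o(1)$ over $\sigma$, all its queries and all parts of its output are balanced. In that event it behaves identically on $f^\sigma$, where its output costs at least $\gamma F$. ∎

To treat explicit functions, we follow the list-decoding method of Dobzinski and Vondrák [7]. We use the following standard fact [11]. For all $\nu$ and $\epsilon>0$ there is an explicit binary linear code with message length $\nu$ and block length $\mathrm{poly}(\nu,1/\epsilon)$, for which all codewords agreeing with a given word in at least a $(1+\epsilon)/2$ fraction of positions can be listed in time $\mathrm{poly}(\nu,1/\epsilon)$.

**Lemma 2.3.** *Let a template satisfy the three inequalities of Lemma 2.2, with $h$ a power of two. Given a formula $\Psi$ with $\nu\ge s$ variables and at most one solution, one can construct in polynomial time an instance of (1), with a circuit for $f$, whose optimum is at least $\gamma F$ if $\Psi$ is unsatisfiable and at most $3F$ otherwise. Curvature and prices are as in Lemma 2.2.*

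*Proof.* Let $C$ be the code above with $\epsilon=1/s^2$, and let $r$ be its block length. Index the clients of each type by the positions of the code, and the homes of each type by $\{0,1\}^b$, where $h=2^b$. View messages as elements of $\mathbb F_{2^\nu}$, and fix $\zeta_1,\dots,\zeta_b$ linearly independent over $\mathbb F_2$. If $\Psi$ has a solution $w$, let $\sigma$ send position $k$ to the home $\sigma_k=(C(\zeta_1w)_k,\dots,C(\zeta_bw)_k)$.

Suppose $S$ is unbalanced, as witnessed by $e$ and $\ell$. By averaging over types, there is a type whose set $P$ of positions in $S_e$ satisfies
$$\sum_{k\in P}\big(\mathbf 1[\sigma_k=u]-1/h\big)\ge\epsilon r$$
for some $u\in\{0,1\}^b$. Expanding the indicator in characters gives a nonzero $\zeta$ in the span of the $\zeta_i$ with $\big|\sum_{k\in P}(-1)^{C(\zeta w)_k}\big|\ge\epsilon r$. Hence one of the four words that are constant on $P$ and on its complement agrees with $C(\zeta w)$ in at least $(1+\epsilon)r/2$ positions.

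On input $S$, the circuit list-decodes these words for every hyperedge and type. It divides the resulting messages by each possible $\zeta$ and tests them against $\Psi$. If it finds a solution it evaluates $f^\sigma(S)$, and otherwise it evaluates $\bar f(S)$. Thus it computes $f^\sigma$ if $\Psi$ is satisfiable and $\bar f$ if not. After modulation, the cost bounds from the proof of Lemma 2.2 apply. ∎

Deciding such formulas in randomized polynomial time implies NP = RP [18].

**Main results.** Table 1 summarizes the following two theorems.

**Theorem 2.4.** *For SFL with at most $n$ clients and curvature at most $\kappa\in[0,1]$, the best approximation factor achievable in randomized polynomial time is*
$$\Theta\Big(\min\Big\{\log\log n,\ \log\frac{2}{1-\kappa}\Big\}\Big).$$

**Theorem 2.5.** *SJRP has a deterministic polynomial-time $O(\log\log\log T)$-approximation. No randomized polynomial-time algorithm achieves $o(\log\log\log n)$ on instances with at most $n$ clients and $n$ periods, even with one demand per item.*

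Both lower bounds hold for all algorithms making at most $2^{n^{1/3}}$ value queries. Unless NP = RP, they also hold for randomized polynomial-time algorithms that receive a circuit for $f$.

| Problem | Previous factor | Optimal factor |
|---|---|---|
| SFL | $O(\log\log n)$ [1] | $\Theta(\log\log n)$ |
| SFL, curvature $\le\kappa$ | the above, or $\frac1{1-\kappa}$ [12] | $\Theta(\min\{\log\log n,\log\frac2{1-\kappa}\})$ |
| SJRP | $O(\log\log T)$ [2] | $\Theta(\log\log\log T)$ |

*Table 1: Summary of results.*

## 3 Submodular facility location

The upper bound in Theorem 2.4 follows from [1] and a standard sampling argument.

**Proposition 3.1.** *For arbitrary prices and curvature at most $\kappa<1$, one can find in polynomial time an assignment of expected cost at most $(2+\ln\frac1{1-\kappa})\,\mathrm{LP}$.*

*Proof.* Run $k=\lceil\ln\frac1{1-\kappa}\rceil$ rounds. In each round, every site $\ell$ draws $\theta\in[0,1]$ uniformly and claims the clients with $z^\ell_v>\theta$. The claims of one round have expected cost LP.

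A client is never claimed with probability at most $e^{-k}\le1-\kappa$. We then send it to its cheapest site, at extra cost at most $f(v)+\min_\ell p(v,\ell)$. By (2), the expected extra cost is at most LP in total. ∎

The lower bound starts from the usual set cover gap. If there is a client for every $h$-subset of $2h$ sites, then sending each client to one of its own sites uses more than $h$ sites. In a metric space this gap disappears, because all these clients can share one nearby site. We glue many copies together so that every such shortcut is penalized. The gluing uses cosets of groups of elementary matrices, as in the high-dimensional expanders of Kaufman and Oppenheim [13]. The property we need is a form of the gate property of buildings, and we prove it directly.

**Construction.** Let $h$ be a power of two, and set
$$m=2h,\qquad q=m^2,\qquad B=\binom mh,\qquad\rho=mB,\qquad\tau=\rho m+2.$$
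Let $G$ be the group of invertible $m\times m$ matrices over $\mathbb F_q[t]/(t^\tau)$, with rows and columns indexed by $\mathbb Z_m$. Writing $E_{i,j}$ for the matrix units, define the subgroups
$$H_j=\{\mathrm{Id}+at\,E_{j+1,j}:a\in\mathbb F_q\},\qquad K_j=\langle H_i:i\ne j\rangle .$$
Right multiplication by an element of $H_j$ adds $at$ times column $j+1$ to column $j$.

Every element of $K_j$ has entries of degree less than $m$. Indeed, the units $E_{i+1,i}$ with $i\neq j$ are the edges of a directed path on $m$ vertices, so any product of $m$ of them vanishes.

For $x\in G$, let $\deg_j(x)$ be the largest degree in column $j$, using representatives of degree less than $\tau$. Call $j$ *low* for $x$ if $\deg_j(x)\le\deg_{j+1}(x)\le\tau-2$.

**Lemma 3.2.** *(a) A product of at most $\rho$ elements of $\bigcup_jK_j$ has a low index. (b) Each coset $xH_j$ contains at most one matrix for which $j$ is low.*

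*Proof.* (a) All entries of the product have degree at most $\rho m=\tau-2$. Choose $j$ so that $\deg_{j+1}$ is largest.

(b) Suppose $j$ is low for $x$. Column $j+1$ is nonzero, since $x$ is invertible. Adding $at$ times this column to column $j$, with $a\neq0$, raises $\deg_j$ to $\deg_{j+1}(x)+1$ and leaves column $j+1$ unchanged. So $j$ is not low for any other element of the coset. ∎

The template is as follows.

- **Sites** are the pairs $(j,gK_j)$ with $j\in\mathbb Z_m$ and $g\in G$.
- **Types** are the pairs $(g,A)$ with $g\in G$, $A\subseteq\mathbb Z_m$ and $|A|=h$. The homes of $(g,A)$ are the sites $(j,gK_j)$ with $j\in A$.
- **Prices** come from the bipartite graph joining each type to its homes. Vertices at graph distance $d$ are at distance $\min\{d,\rho\}/B$. This is a metric.
- **Point hyperedges**, one for each $g\in G$, contain all types $(g,A)$ and have weight $1$.
- **Coset hyperedges**, one for each $j$ and each coset $P$ of $H_j$, contain all types $(g,A)$ with $g\in P$ and $j\notin A$, and have weight $m$.

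**Lemma 3.3.** *This template has $\mathrm{FRAC}\le5|G|$, $\mathrm{INT}\ge h|G|$ and $\sum_e\omega_e|e|\le8^m|G|$.*

*Proof.* The prices contribute $|G|$ to FRAC. A point hyperedge has $m$ homes, so these hyperedges contribute $2|G|$. A coset hyperedge of $H_j$ has $m-1$ homes, because $H_j\subseteq K_i$ for all $i\ne j$. There are $m|G|/q=|G|/m$ coset hyperedges, so they contribute at most $2|G|$. Moreover, $\sum_e\omega_e|e|\le(1+q)B|G|\le8^m|G|$.

For INT, fix a representative $g_\ell$ of the coset of each site $\ell$. Suppose a type $(g,A)$ is at graph distance less than $\rho$ from $\ell$. Following a shortest path shows that $g_\ell^{-1}g$ is a product of at most $\rho$ elements of $\bigcup_jK_j$. By Lemma 3.2(a), we may fix a low index $j(g,\ell)$ for $g_\ell^{-1}g$. It does not depend on $A$.

Given an assignment $\varphi$, we charge at least $h$ to each $g\in G$.

1. Suppose some type $(g,A)$ is assigned at graph distance at least $\rho$. We charge its price, which is $m$.

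2. Otherwise, suppose some type $(g,A)$ is assigned to a site $\ell$ with $j=j(g,\ell)\notin A$. This type belongs to the coset hyperedge of $gH_j$, which therefore pays $m$ for using $\ell$. We charge this payment. Applying Lemma 3.2(b) to $g_\ell^{-1}gH_j$ shows that no other element of $G$ is charged the same payment.

3. Otherwise, $j(g,\varphi(g,A))\in A$ for every $A$. Then the indices $j(g,\ell)$, taken over the sites $\ell$ used by the point hyperedge of $g$, meet every $h$-subset of $\mathbb Z_m$. So this hyperedge uses more than $h$ sites, and we charge its cost.

The charges are disjoint, so $\mathrm{INT}\ge h|G|$. ∎

*Proof of Theorem 2.4.* Since $|G|\le q^{m^2\tau}$, the template has size $2^{2^{O(h)}}$. Take the largest power of two $h$ for which the size is at most $n^{1/4}$ and $64^h\le1/(1-\kappa)$. If none exists, the claimed lower bound is a constant and is trivial.

Otherwise $h=\Omega(\min\{\log\log n,\log\frac2{1-\kappa}\})$, and Lemma 2.2 applies with $F=5|G|$ and $\gamma=h/5$. The resulting prices are still metric distances. For circuits, use Lemma 2.3 with a template of size at most $\nu$. ∎

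## 4 Submodular joint replenishment

### 4.1 An $O(\log\log\log T)$-approximation

The algorithm concentrates the fractional solution twice, without increasing its cost by more than a constant factor. The first step leaves each client with $O(\log T)$ options, and the second with $O(\log\log T)$. The final rounding loses the logarithm of the number of options.

The use of a dyadic tree, and of charging to bands of the Lovász extension, follows Bosman and Olver [2]. Recursing on the depths of a tree is familiar from the interior point problem [3]. The main new ingredient is Lemma 4.3, which allows rounding after the second step.

We begin with the rounding, which is a variant of the one in [2] that permits the cost function to grow.

**Lemma 4.1.** *Let $g_1,\dots,g_m$ be polymatroid functions on a set $U$, and let $y^1,\dots,y^m\in\mathbb R_+^U$ satisfy $\sum_cy^c\ge\mathbf 1$. Put $U_c=\{v:\sum_{i\le c}y^i_v<1\}$. Suppose $\delta_1,\dots,\delta_{m-1}\ge0$ satisfy $g_{c+1}(S)\le g_c(S)+\delta_c$ for all $S\subseteq U_c$. Then one can efficiently partition $U$ into sets $I_c\subseteq U_{c-1}$ with*
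$$\sum_cg_c(I_c)\le K\Big(\sum_c\hat g_c(y^c)+\sum_c\delta_c\Big),\qquad K=\lceil\log_2(m+1)\rceil .$$

*Proof.* Let $\nu(c)\in\{0,\dots,K-1\}$ be the exponent of $2$ in $c$. Start with $Y=0$. In step $c=1,\dots,m$, add $y^c$ to $Y$ on the unassigned elements. Assign to $I_c$ all elements with $Y_v\ge1-\nu(c)/K$, and reset their entries to zero. After step $c$, the unassigned elements lie in $U_c$. Hence $I_c\subseteq U_{c-1}$, and every element is eventually assigned.

For $0\le t<K$, track the potential
$$\Phi_t=\int_{1-(t+1)/K}^{1-t/K}g(\{v:Y_v>\theta\})\,d\theta ,$$
where $g$ is the current function. Step $c$ affects it in three ways.

- Switching from $g_{c-1}$ to $g_c$ raises $\Phi_t$ by at most $\delta_{c-1}/K$, where $\delta_0=0$.
- Adding $y^c$ raises $\Phi_t$ by some $\iota_{c,t}\ge0$. By subadditivity, $\sum_t\iota_{c,t}\le\hat g_c(y^c)$.
- Resetting entries does not raise $\Phi_t$.

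Let $t=\nu(c)$. Just before the reset in step $c$, we have $\Phi_t\ge g_c(I_c)/K$. On the other hand, $\Phi_t=0$ after step $c-2^t$, because that index is either $0$ or divisible by $2^{t+1}$. Therefore
$$\frac{g_c(I_c)}K\le\sum_{c-2^t<i\le c}\Big(\iota_{i,t}+\frac{\delta_{i-1}}K\Big).$$
For each fixed $t$, these ranges of $i$ are disjoint. Summing over $c$ proves the lemma. ∎

**Windows.** Solve the relaxation. Let $W_v$ be the set of periods whose price for $v$ is at most twice the fractional price of $v$. This set is an interval, and by Markov's inequality it carries at least half of the mass of $v$.

Restrict each client to its window and rescale its mass to $1$. The resulting vectors $z^\ell$ satisfy $C:=\sum_\ell\hat f(z^\ell)\le2\,\mathrm{LP}$. Any assignment within the windows has total price at most $2\,\mathrm{LP}$, so only the opening cost remains to be bounded.

Pad the horizon to $2^D$ periods, where $D=2^m-1$ and $m\ge1$ is as small as possible. The padded horizon has polynomial length, and $m=O(\log\log T)$.

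**Step 1: from periods to depths.** Build the complete binary tree on the periods. For a node $u$, let $Z^u$ be the sum of the vectors $z^\ell$ below $u$, and put $a^u=Z^u\wedge\frac12$. Define
$$\xi^u=\begin{cases}Z^u-a^u&\text{if $u$ is a leaf,}\\ a^{u'}+a^{u''}-a^u&\text{if $u$ has children $u',u''$.}\end{cases}$$
Applying (4) at every node and summing gives $\sum_u\hat f(\xi^u)\le C$. Telescoping gives $\sum_u\xi^u_v=\frac12$ for every $v$.

We have $\xi^u_v>0$ only if $Z^u_v>\frac12$, and the nodes with $Z^u_v>\frac12$ form a path from the root. Extend this path to a leaf where $v$ has positive mass, and let $u_v(d)$ be its node at depth $d$. Set $u_v(D+1)=u_v(D)$.

Let $f_d=f_{\mathcal P}$, where $\mathcal P$ groups the clients by $u_v(d)$. These partitions become finer as $d$ grows. For $0\le d\le D$, put $x^d_v=2\xi_v^{u_v(d)}$. Then
$$\sum_dx^d=\mathbf 1,\qquad\sum_d\hat f_d(x^d)\le2C .$$
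Call a depth *admissible* for $v$ if it is at least the smallest $d$ with $x^d_v>0$.

**Lemma 4.2.** *If every client is given an admissible depth, and $S_d$ is the set of clients given depth $d$, then there is an assignment within the windows of opening cost at most $3\sum_df_d(S_d)$.*

*Proof.* Mark three periods of each node: its first, its last, and the last period of its left child if it has one. It suffices to show that, for admissible $d$, a marked period of $u_v(d)$ lies in $W_v$.

Let $u$ be the shallowest node with $\xi^u_v>0$. If $u$ is a leaf, it lies in $W_v$. Otherwise $v$ has mass in both children of $u$, so $W_v$ contains the last period of the left child. Every deeper node on the path meets $W_v$ but does not contain it. Since $W_v$ is an interval, it contains an endpoint of that node. ∎

**Step 2: from depths to scales.** We repeat the merging on the dyadic intervals $J=[\alpha,\beta)$ of $[0,2^m)$. Put $b^J=(\sum_{d\in J}x^d)\wedge\frac12$.

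- If $J=\{d\}$, let $\mu(J)=d$ and $\eta^J=x^d-b^J$.
- Otherwise, let $\mu=\mu(J)$ be the midpoint, let $J^-=[\alpha,\mu)$ and $J^+=[\mu,\beta)$, and let $\eta^J=b^{J^-}+b^{J^+}-b^J$.

In the second case,
$$\hat f_\mu(\eta^J)+\hat f_\alpha(b^J)\le\hat f_\alpha(b^{J^-})+\hat f_\mu(b^{J^+}).$$
To see this, fix a part $P$ of the partition at depth $\alpha$, and start from $b^{J^-}$ restricted to $P$. For each part $P'\subseteq P$ at depth $\mu$ in turn, add $b^{J^+}$ restricted to $P'$, truncate at $\frac12$, and apply (4). The amount removed is $\eta^J$ restricted to $P'$. The final vector is $b^J$ restricted to $P$.

Summing over $J$ gives
$$\sum_J\hat f_{\mu(J)}(\eta^J)\le2C,\qquad\sum_J\eta^J_v=\tfrac12 .\tag{5}$$

As before, $\eta^J_v>0$ only if $v$ has mass greater than $\frac12$ in $J$, and such intervals form a chain. In the smallest of them, choose a depth $d_v$ with $x_v^{d_v}>0$. For $0\le c\le m$, let $J_c(v)=[\alpha_c(v),\beta_c(v))$ be the dyadic interval of length $2^c$ containing $d_v$. All the $\eta$-mass of $v$ lies on these intervals.

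Define $A_c$ and $B_c$ as the functions $f_{\mathcal P}$ for the partitions that group clients by
$$\big(J_c(v),\,u_v(\alpha_c(v))\big)\qquad\text{and}\qquad\big(J_c(v),\,u_v(\beta_c(v))\big),$$
respectively. By Lemma 2.1, $A_c\le B_c$, and $\Delta_c:=A_{c-1}-A_c$ is nonnegative and monotone. The functions $B_c$ need not be ordered, but their growth is controlled by $\Delta_c$.

**Lemma 4.3.** *For $1\le c\le m$, we have $B_{c-1}-B_c\le\Delta_c$.*

*Proof.* All four functions are sums over the value of $J_c(v)$. So we may assume that every client in the argument $S$ has $J_c(v)=[\alpha,\beta)$, with midpoint $\mu$. Split $S$ into $S^-$ and $S^+$ according to which half contains $d_v$. By Lemma 2.1,
$$\begin{aligned}(B_{c-1}-A_{c-1})(S)&=(f_\mu-f_\alpha)(S^-)+(f_\beta-f_\mu)(S^+)\\&\le(f_\mu-f_\alpha)(S)+(f_\beta-f_\mu)(S)\\&=(B_c-A_c)(S).\end{aligned}$$
Rearranging proves the claim. ∎

**Step 3: rounding.** For $0\le c<m$, the midpoint of $J_{c+1}(v)$ is either $\alpha_c(v)$ or $\beta_c(v)$. Put the mass $\eta_v^{J_{c+1}(v)}$ into a vector $\bar y^c$ in the first case and into a vector $y^c$ in the second. Also add $\eta_v^{J_0(v)}$ to $\bar y^0_v$. By (5),
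$$\sum_c\hat A_c(\bar y^c)\le2C,\qquad\sum_c\hat B_c(y^c)\le2C .$$
Every client has $\sum_c\bar y^c_v\ge\frac14$ or $\sum_cy^c_v\ge\frac14$. Split the clients into two groups accordingly, and restrict all vectors to the group under consideration.

*First group.* Apply Lemma 4.1 to the functions $A_c$ and vectors $4\bar y^c$, in the order $c=0,\dots,m-1$. The functions decrease, so we may take every $\delta$ to be zero. We obtain $\sum_cA_c(I_c)\le8KC$.

Give $v\in I_c$ the depth $\alpha_c(v)$. The lemma guarantees that $\bar y^{c'}_v>0$ for some $c'\ge c$. If $c'=0$, then $\alpha_c(v)=d_v$, which is admissible. Otherwise $v$ has $x$-mass in both halves of $J_{c'+1}(v)$, so the midpoint $\alpha_{c'}(v)$ is admissible. Since $\alpha_c(v)\ge\alpha_{c'}(v)$, the chosen depth is admissible too.

*Second group.* Apply Lemma 4.1 to the functions $B_c$ and vectors $8y^c$, in the order $c=m-1,\dots,0$. Let
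$$Q_c=\Big\{v:\sum_{i\ge c}8y^i_v<1\Big\},\qquad Y^c=\sum_{i\le c}8y^i .$$
By Lemma 4.3 and the monotonicity of $\Delta_c$, we may use $\delta=\Delta_c(Q_c)$ for the passage from $B_c$ to $B_{c-1}$. Each client has total mass at least $2$, so $Y^{c-1}\ge1$ on $Q_c$. Hence
$$\Delta_c(Q_c)\le\hat\Delta_c(Y^{c-1})\le\hat A_{c-1}(Y^{c-1})-\hat A_c(Y^c)+\hat A_c(8y^c).$$
Summing over $1\le c<m$ and using $A_c\le B_c$ gives
$$\sum_c\Delta_c(Q_c)\le\sum_{c\ge0}\hat A_c(8y^c)\le16C .$$
We obtain $\sum_cB_c(I_c)\le32KC$. Give $v\in I_c$ the depth $\beta_c(v)$, which exceeds $d_v$ and is therefore admissible.

By subadditivity, the two groups together satisfy $\sum_df_d(S_d)\le40KC$. Lemma 4.2 yields an assignment of total cost at most $(240K+2)\,\mathrm{LP}$. Since $K=O(\log\log\log T)$, this proves the upper bound in Theorem 2.5. ∎

### 4.2 A matching lower bound

In the hard instance, periods are the leaves of a very wide tree, and the homes of a type branch off one root-to-leaf path. Their depths are obtained by two nested roundings, which mirror the two steps of the algorithm.

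**Construction.** Let $h$ be a power of two, and set
$$k=2h,\qquad M=2^k,\qquad N=4^{2M},\qquad D=2N,\qquad R=2D^2 .$$
Let $\mathrm{up}(u,w)$ denote the multiple of $w$ in $[u+w,u+2w)$.

The **periods** are the strings in $\{0,\dots,R\}^D$, in lexicographic order.

A **type** is a tuple $(x,d,u,A)$ with $x\in\{1,\dots,R\}^D$, integers $0\le d<N$ and $0\le u<M$, and an $h$-subset $A$ of $\{0,\dots,k-1\}$. For $t\in A$, put
$$c_t=\mathrm{up}(u,2^t),\qquad\alpha_t=\mathrm{up}(d,4^{c_t}).$$
Both increase strictly with $t$, and we have $1\le c_t<2M$ and $\alpha_t<D$. We call the $\alpha_t$ the *depths* of the type. Its homes are the $h$ strings $x_1\cdots x_{\alpha_t}0\cdots0$.

The **price** is zero for periods that agree with $x$ in the first $\alpha_{\min A}$ symbols, and infinite elsewhere. The periods of price zero form an interval containing all the homes. These are therefore SJRP prices, with the deadline at the end of the interval.

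A *line in direction* $a$ is a set $X$ of $R$ strings in $\{1,\dots,R\}^D$ that differ only in position $a$. For a set $\Lambda$ of integers, the hyperedge $e(X,a,\Lambda)$ contains every type with $x\in X$ whose depths $\alpha_t\ge a$ all lie in $\Lambda$. Homes of depth less than $a$ are shared by the whole line, so
$$|L(e(X,a,\Lambda))|\le D+R|\Lambda| .$$

For every $1\le a\le D$ and every line $X$ in direction $a$, we include the following **hyperedges**:

- $e(X,a,\emptyset)$, with weight $h$;
- $e(X,a,\Lambda_{a,b})$ for each $0\le b<2M$, with weight $1/(2MD)$.

The sets $\Lambda_{a,b}$ are defined in two stages. Let $C_b$ consist of the multiples of $2^t$ in $(b,b+2^{t+1}]$, over all $0\le t<k$. Let $\Lambda_{a,b}$ consist of the multiples of $4^c$ in $[a,a+2\cdot4^c)$, over all $c\in C_b$. Thus $|\Lambda_{a,b}|\le4k=8h$.

**Lemma 4.4.** *This template has $\mathrm{FRAC}\le9R^D$ and $\mathrm{INT}\ge hR^D/384$.*

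*Proof.* There are $R^{D-1}$ lines in each direction. Hence $\mathrm{FRAC}\le R^{D-1}(D^2+D+8R)\le9R^D$.

Fix an assignment of finite cost. For each type, let $\lambda$ be the length of the longest common prefix of $x$ and its assigned period. Then $\lambda\ge\alpha_{\min A}$.

Within $e(X,a,\Lambda)$, two types with $\lambda\ge a$ use different periods if they differ in $x$ or in $\lambda$. The total cost is therefore at least $\sum_x\mathrm{cost}(x)$. Here $\mathrm{cost}(x)$ is the weighted sum, over the hyperedges whose line contains $x$, of the number of distinct values $\lambda\ge a$ among their types with string $x$. We fix $x$ and show that $\mathrm{cost}(x)\ge h/384$.

If some type has $\lambda>\alpha_{\max A}$, then the hyperedge with $a=\lambda$ and $\Lambda=\emptyset$ already contributes $h$. Assume that no type does.

*Each type contributes on a rectangle.* For a given type, define $c$ by $4^c\le\lambda-d<4^{c+1}$. Then $c_{\min A}\le c\le c_{\max A}$. Let $t$ be the smallest element of $A$ with $c_t\ge c$, and call it the *scale* of the type. We have
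$$u<c<u+2^{t+1}.\tag{6}$$
Consider the integer pairs $(a,b)$ with
$$d+\tfrac12\,4^c\le a<d+\tfrac34\,4^c,\qquad u\le b<u+2^t .$$
There are $4^{c-1}2^t$ of them. Each satisfies $1\le a\le D$, $0\le b<2M$ and
$$4^{c-1}<\lambda-a<4^{c+1}.\tag{7}$$

For each such pair, the type belongs to $e(X,a,\Lambda_{a,b})$. To check this, let $t'\in A$.

- If $t'<t$, then $c_{t'}\le c-1$, so $\alpha_{t'}<d+2\cdot4^{c-1}\le a$.
- If $t'\ge t$, then $b<c_{t'}<b+2^{t'+1}$, so $c_{t'}\in C_b$. Also $a<\alpha_{t'}<a+2\cdot4^{c_{t'}}$, so $\alpha_{t'}\in\Lambda_{a,b}$.

Let $\mathcal R_\lambda$ be the union of the rectangles of all types with string $x$ and value $\lambda$. We have shown that
$$\mathrm{cost}(x)\ge\frac1{2MD}\sum_\lambda|\mathcal R_\lambda| .$$

*The rectangles cover a large area.* For fixed $(d,u)$, the scales that occur meet every $h$-subset of $\{0,\dots,k-1\}$, so there are more than $h$ of them. Thus at least $hNM$ triples $(d,u,t)$ occur. Choose one witnessing type for each triple.

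Consider the witnesses with given values of $\lambda$ and $c$, and let $t^*$ be their largest scale. There are at most $3\cdot4^c$ choices of $d$. By (6), there are at most $\sum_{t\le t^*}2^{t+1}<4\cdot2^{t^*}$ choices of $(u,t)$. So the number of these witnesses is at most $48$ times the size of the rectangle of one with scale $t^*$.

For fixed $\lambda$, condition (7) shows that a pair $(a,b)$ lies in rectangles for at most two values of $c$. Hence at most $96|\mathcal R_\lambda|$ witnesses have value $\lambda$. It follows that
$$\mathrm{cost}(x)\ge\frac{hNM}{96\cdot2MD}=\frac h{384}.\qquad∎$$

The template has size $2^{2^{2^{O(h)}}}$. Taking the largest $h$ for which the size is at most $n^{1/4}$ gives $h=\Omega(\log\log\log n)$. Lemmas 2.2 and 2.3, with $\kappa=1$, now give the lower bounds in Theorem 2.5. ∎

## 5 Conclusion and Discussion

Neither submodular facility location nor submodular joint replenishment admits a constant-factor approximation. Their optimal factors are $\Theta(\log\log n)$ and $\Theta(\log\log\log T)$. For facility location, a constant factor is possible exactly when the curvature is bounded away from $1$.

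The algorithm of Section 4.1 uses only that the sublevel sets of each price function are intervals. It therefore also gives a triply logarithmic factor, in the number of sites, for facility location on the line. The lower bound of Section 3 thus depends on the geometry of the metric.

Two questions remain. Our hard functions are sums of nested truncations, and we do not know whether explicitly listed coverage functions are equally hard. The doubly logarithmic bound of [2] also covers inventory routing, whose costs are not submodular, and the optimal factor for that problem is not settled here.
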